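\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\Pr}{\mathbb{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\title{Assouad's theorem in $\ell_1$ with distortion independent of the snowflaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $\e\in(0,1/3]$ and $D>1$. We prove that the $(1-\e)$-snowflake of every subset of $L_1$ with doubling constant $K$ embeds with distortion $D$ into $\ell_1^N$, where $N=(\log K)^{\frac{1}{2\e}+o(1)}$, and that dimension $(\log K)^{\frac1{2\e}-\frac12-o(1)}$ is necessary even for sets of at most $K$ points. Thus, in contrast to Hilbert space, the degree of the dependence on $\log K$ tends to $\infty$ as $\e\to0$, and it does so at the rate $1/(2\e)$. The same examples show that $\ell_1$ admits no polylogarithmic dimension reduction even with constant average distortion.
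\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, metric spaces have more than one point and balls are closed. We say that $(X,d)$ has doubling constant $K$ if each ball of radius $r$ lies in a union of at most $K$ balls of radius $r/2$. We always take $K\ge2$. In particular, an $n$-point space has doubling constant $n$. A mapping $f$ from $X$ to a normed space has distortion at most $D$ if, after rescaling, $d(x,y)\le\|f(x)-f(y)\|\le Dd(x,y)$ for all $x,y\in X$. The $(1-\e)$-snowflake of $X$ is the metric space $(X,d^{1-\e})$. The symbols $\lesssim,\gtrsim,\asymp$ hide universal constant factors.

Assouad's theorem~\cite{Ass83} embeds the $(1-\e)$-snowflake of any space with doubling constant $K$ into $\R^N$, with dimension and distortion depending only on $K$ and $\e$. Naor and Neiman~\cite{NN12} showed that the dimension can be taken to be $O(\log K)$, whatever the value of $\e$. The distortion must then grow with both $K$ and $1/\e$. This paper is about the opposite end of the tradeoff: how large must the dimension be if the distortion is to be an absolute constant?

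For the question to make sense, $X$ should be a subset of an infinite dimensional version of the target. For subsets of Hilbert space the answer is known. Gottlieb--Krauthgamer~\cite{GK11} and Bartal--Recht--Schulman~\cite{BRS11} embedded their snowflakes with distortion arbitrarily close to $1$, and for each fixed $\e$ the dimension in~\cite{BRS11} is $(\log K)^{1+o(1)}$, which is essentially the volumetric lower bound. Some snowflaking is needed, because the problem of Lang and Plaut~\cite{LP01} was recently answered in the negative~\cite{OAI-LP}.

The other central case is $L_1$. Here Brinkman and Charikar~\cite{BC05} proved that, without snowflaking, $n$ points can require dimension $n^{c/D^2}$ for distortion $D$, and this remains true when the doubling constant is bounded~\cite{LMN05}. However, for fixed $\e$ the snowflakes of these examples embed into Hilbert space with bounded distortion~\cite{LMN05}. They therefore leave open the possibility that snowflakes of $L_1$ behave like those of Hilbert space, and in particular that they satisfy the Johnson--Lindenstrauss lemma~\cite{JL84}. We show that this is not so, and we find the bound that holds instead.

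Let $N(K,\e,D)$ be the least $N$ such that for every $X\subseteq L_1$ with doubling constant $K$, the $(1-\e)$-snowflake of $X$ embeds into $\ell_1^N$ with distortion at most $D$.

\begin{theorem}\label{thm:main}
Fix $\e\in(0,1/3]$ and $D>1$. Then, as $K\to\infty$,
\begin{equation}\label{eq:main}
(\log K)^{\frac1{2\e}-\frac12-o(1)}\le N(K,\e,D)\le(\log K)^{\frac1{2\e}+o(1)}.
\end{equation}
The lower bound holds already for subsets of $L_1$ with at most $K$ points.
\end{theorem}

Hence~\eqref{eq:main}, with $K=n$, also describes dimension reduction for snowflakes of arbitrary $n$-point subsets of $L_1$. The upper bound is uniform in all the parameters: there is a universal constant $C$ such that for $K\ge2$, $\e\in(0,1/3]$ and $\delta\in(0,1/2]$,
\begin{equation}\label{eq:explicit}
N(K,\e,1+\delta)\le\frac{(\log\log(3K))^2}{\delta^3}\left(\frac{C\log K}{\delta^2}\right)^{\frac1{2\e}}.
\end{equation}
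For fixed $K$ and $\delta$ this is $e^{O(1/\e)}$. Exponential growth in $1/\e$ is unavoidable even when $K$ is a universal constant, by the lower bound of~\cite{LMN05} for the Laakso graph of depth $\lceil1/\e\rceil$, which is $O(1)$-equivalent to its own $(1-\e)$-snowflake.

\subsection{Large distortion and average distortion}

The obstruction in Theorem~\ref{thm:main} persists until the distortion reaches roughly $\sqrt{\log K}$, and it weakens at a rate that we can identify.

\begin{theorem}\label{thm:tradeoff}
Fix $\e\in(0,1/3]$ and $\gamma\in(0,1/2)$. Then, as $K\to\infty$,
$$
(\log K)^{\frac{1-2\gamma}{2\e}-2}\le N\big(K,\e,(\log K)^\gamma\big)\le(\log K)^{\max\left\{1,\frac{1-2\gamma}{2\e}\right\}+o(1)}.
$$
\end{theorem}

Our lower bounds use only that the \emph{average} distance is not contracted. For this reason they also say something when $\e=0$. The examples of~\cite{BC05,LMN05} are planar graphs, so they embed into the real line with constant average distortion~\cite{Rab08}. General subsets of $L_1$ are very different.

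\begin{theorem}\label{thm:average}
There is a universal constant $c>0$ with the following property. For all $n\ge2$ and $D\ge1$ there are a set $X\subseteq L_1$ with $|X|\le n$ and a probability measure $\mu$ on $X$ with $\iint\|x-y\|_1\,d\mu(x)d\mu(y)=1/2$, such that every $1$-Lipschitz mapping $F:X\to\ell_1^N$ satisfies
$$
\iint\|F(x)-F(y)\|_1\,d\mu(x)d\mu(y)\ge\frac1D\implies N\gtrsim D^{-7/2}\exp\left(\frac{c\sqrt{\log n}}{D}\right).
$$
\end{theorem}

Theorem~\ref{thm:main} does not give the exact exponent. Its two sides differ by a factor of $(\log K)^{1/2+o(1)}$, and its lower bound is superlinear in $\log K$ only when $\e<1/3$. When $\e\ge1/2$ the snowflake of $L_1$ is Hilbertian, so $O(\log n)$ dimensions suffice for $n$ points.

\begin{question}
What is the exact exponent in~\eqref{eq:main}? Is the optimal dimension superlinear in $\log K$ for every $\e<1/2$?
\end{question}

\subsection{Previous work and an overview of the proof of Theorem~\ref{thm:main}}

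That $N(K,\e,1+\delta)$ is finite was shown in~\cite{GK11}, with a bound much larger than the Hilbertian one. Bartal and Gottlieb~\cite{BG16} obtained, for fixed snowflaking, a bound that is polynomial in $\log K$. Naor and Ren~\cite{NR26} recently found a threshold phenomenon for embeddings of Euclidean snowflakes into $\ell_p$. Euclidean snowflakes give no obstruction in $\ell_1$, and we are not aware of an earlier lower bound on $N(K,\e,D)$ that is superlinear in $\log K$.

For the upper bound we work at one scale at a time. Sampling $m$ random cuts preserves a bounded range of distances, as in the work of Ostrovsky and Rabani~\cite{OR02}. We localize the sampling with the random partitions of~\cite{NN12} and the Lov\'asz Local Lemma, following~\cite{ABN08,NN12}. The resulting mapping is discontinuous, so it has to be smoothed. If smoothing multiplies small distances by $\lambda$, then the snowflaking absorbs this loss only below the scale $\lambda^{-1/\e}$, and so $m$ must be about $\lambda^{1/\e}$. The extension theorem of Lee and Naor~\cite{LN05} gives $\lambda\lesssim\log K$. Our Lemma~\ref{lem:smooth} gives $\lambda\lesssim\sqrt{\log K}$, while staying close to the original mapping and retaining a H\"older estimate at the intermediate distances.

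The proof of that lemma combines three known ideas: Ball's duality between Lipschitz extension and Markov chains~\cite{Bal92}; the forward-backward martingale decomposition, as used by Naor--Peres--Schramm--Sheffield~\cite{NPSS06}; and the use of a cubic with flat ends to turn $\ell_2$ estimates into $\ell_1$ estimates, which comes from the recent work on the metric Markov cotype of $\ell_1$~\cite{OAI-MC}. For other appearances of $\sqrt{\log K}$ in the geometry of $L_1$, see Chang--Naor--Ren~\cite{CNR24}.

The lower bound shows that this loss is real. Our example is the set of cells of an arrangement of $M$ nearly orthogonal hyperplanes in $\R^k$, with the Hamming metric. At large scales it looks like a sphere, but a function with a prescribed gradient must either jump by a large amount across a few of the hyperplanes, or have a total jump that is too large by a factor of about $\sqrt k$. When $M^\e$ is smaller than this factor the snowflaking cannot pay for the second option, and the first option requires many coordinates. This is a nonlinear relative of the theorem of Figiel--Johnson--Schechtman~\cite{FJS91} on factorizations of the embedding of Euclidean space into $L_1$.

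\section{Preliminaries}\label{sec:prelim}

We write $\kappa=\log K$ and $\alpha=1-\e$, and we denote the Euclidean norm by $|\cdot|$. An $r$-net is a maximal set of points whose pairwise distances exceed $r$.

Since $\ell_1^N$ is finite dimensional, compactness shows that a metric space embeds into it with distortion at most $D$ as soon as all its finite subsets do. Subsets of a space with doubling constant $K$ have doubling constant $K^2$. It is therefore enough to prove the upper bounds for finite spaces.

We will use the following consequence of~\cite[Lemma~2.2]{NN12}.

\begin{lemma}\label{lem:partition}
Let $(X,d)$ be a finite metric space with doubling constant $K$, let $s>0$, and let $\{x_1,\ldots,x_n\}$ be an $s/4$-net of $X$. There are i.i.d.\ random variables $R_1,\ldots,R_n\in[s/4,s/2]$ such that $j(x)\eqdef\min\{j:\ d(x,x_j)\le R_j\}$ satisfies
$$
d(x,y)<\frac s{40}\implies\Pr[j(x)\neq j(y)]\le\frac{64\kappa\, d(x,y)}{s}.
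$$
\end{lemma}

For the rest of this section $(X,\rho)$ is a finite metric space with doubling constant $K$. We fix $T>0$ and define
\begin{equation}\label{eq:omega}
\omega(t)\eqdef\min\left\{t,\frac{\kappa t^2}{T}\right\}.
\end{equation}

\begin{lemma}\label{lem:markov}
Every stationary reversible Markov chain $Z_0,Z_1,\ldots$ on $X$ satisfies
$$
\E\rho(Z_0,Z_\ell)\lesssim T+\ell\,\E\omega\big(\rho(Z_0,Z_1)\big)\qquad\forall\,\ell\in\N.
$$
\end{lemma}

\begin{proof}
Write $V=\ell\,\E\omega(\rho(Z_0,Z_1))$. Call a step short if its length is at most $T/\kappa$, and long otherwise. Let $Y$ be the total length of the long steps among the first $\ell$ steps, and let $Q$ be the expected sum of the squared lengths of the short ones. By~\eqref{eq:omega},
\begin{equation}\label{eq:YQ}
\E Y\le V\qquad\text{and}\qquad\kappa Q\le TV.
\end{equation}
If $Q=0$ then $\rho(Z_0,Z_\ell)\le Y$ and we are done, so assume that $Q>0$.

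Fix $R>0$ and an $R/8$-net of $X$. A ball of radius $4R$ contains at most $K^6$ net points. We can therefore color the net with at most $K^6$ colors so that distinct points of the same color are more than $4R$ apart. Let $h(x)$ be the vector of distances from $x$ to the color classes. Then $h$ is $1$-Lipschitz in the $\ell_\infty$ norm, and
\begin{equation}\label{eq:frechet}
R<\rho(x,y)\le2R\implies\|h(x)-h(y)\|_\infty\ge\frac{3R}4.
\end{equation}
Indeed, the class of a net point nearest to $x$ is within $R/8$ of $x$ and at distance at least $7R/8$ from $y$.

Define $w(x,y)=(h(y)-h(x))\1_{\{\rho(x,y)\le T/\kappa\}}$, $b(x)=\E[w(Z_0,Z_1)\,|\,Z_0=x]$, and $S=\sum_{i=1}^\ell w(Z_{i-1},Z_i)$. Since $w$ is antisymmetric,
$$
2S=\sum_{i=1}^\ell\big(w(Z_{i-1},Z_i)-b(Z_{i-1})\big)-\sum_{i=1}^\ell\big(w(Z_i,Z_{i-1})-b(Z_i)\big)+b(Z_0)-b(Z_\ell).
$$
The terms of the first sum are martingale differences. By reversibility, so are the terms of the second sum when they are read backwards. Each of these terms, as well as $b(Z_0)$ and $b(Z_\ell)$, has expected squared $\ell_\infty$ norm at most $4Q/\ell$. Martingale differences $\xi_i$ in $\ell_p$, $p\ge2$, satisfy $\E\|\sum_i\xi_i\|_p^2\lesssim p\sum_i\E\|\xi_i\|_p^2$ (see~\cite{NPSS06}). For $p=2+6\kappa$ the $\ell_p$ and $\ell_\infty$ norms on $K^6$ coordinates differ by a factor of at most $e$. Hence $\E\|S\|_\infty^2\lesssim\kappa Q$.

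We have $\|h(Z_\ell)-h(Z_0)\|_\infty\le Y+\|S\|_\infty$, so by~\eqref{eq:frechet},
$$
\Pr\left[R<\rho(Z_0,Z_\ell)\le2R\ \wedge\ Y\le\frac R4\right]\le\Pr\left[\|S\|_\infty\ge\frac R2\right]\lesssim\frac{\kappa Q}{R^2}.
$$
If instead $\rho(Z_0,Z_\ell)\le2R$ and $Y>R/4$, then $\rho(Z_0,Z_\ell)\le8Y$. Summing over $R=2^j\sqrt{\kappa Q}$, $j\ge0$, we conclude that
\begin{equation*}
\E\rho(Z_0,Z_\ell)\lesssim\sqrt{\kappa Q}+\E Y\stackrel{\eqref{eq:YQ}}{\le}\sqrt{TV}+V\lesssim T+V.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:smooth}
Suppose that $u:X\to\{0,1\}^m$ satisfies $\|u(x)-u(y)\|_1\le\rho(x,y)+T$ for all $x,y\in X$. Then there is $F:X\to[0,1]^m$ such that $\|F(x)-u(x)\|_1\lesssim T$ for all $x\in X$, and
$$
\rho(x,y)\le T\implies\|F(x)-F(y)\|_1\lesssim\min\left\{\sqrt\kappa\,\rho(x,y),\sqrt{T\rho(x,y)}\right\}.
$$
\end{lemma}

\begin{proof}
We first find $\Psi:X\to[0,1]^m$ such that for all distinct $x,y\in X$,
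\begin{equation}\label{eq:Psi}
\frac{|\Psi(x)-u(x)|^2}{T}\lesssim1\qquad\text{and}\qquad\frac{|\Psi(x)-\Psi(y)|^2}{\omega(\rho(x,y))}\lesssim1.
\end{equation}
These ratios form a finite family of convex functions of $\Psi$. By the minimax theorem it suffices to show that every convex combination of them has minimum $O(1)$. Let $\lambda_x$ and $\lambda_{xy}=\lambda_{yx}$ be the coefficients of such a combination. Choose a strictly positive probability vector $\pi$ on $X$ with $\pi(x)\ge\lambda_x/2$, and set $c(x,y)=T\lambda_{xy}/\omega(\rho(x,y))$. The combination is at most $2\mathcal E(\Psi)/T$, where
$$
\mathcal E(\Psi)\eqdef\sum_x\pi(x)|\Psi(x)-u(x)|^2+\frac12\sum_{x\ne y}c(x,y)|\Psi(x)-\Psi(y)|^2.
$$

For large enough $t>0$ there is a stochastic matrix $P$ whose off-diagonal entries are $c(x,y)/(t\pi(x))$. It is reversible with respect to $\pi$, and the associated stationary chain satisfies $\E\omega(\rho(Z_0,Z_1))\le T/t$. Define
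$$
\Psi=\big(I+t(I-P)\big)^{-1}u=\sum_{\ell=0}^\infty p_\ell P^\ell u,\qquad\text{where}\quad p_\ell=\frac{t^\ell}{(1+t)^{\ell+1}}.
$$
Here $\sum_\ell p_\ell=1$ and $\sum_\ell\ell p_\ell=t$. In particular, $\Psi$ takes values in $[0,1]^m$. With scalar products taken in $L_2(\pi;\R^m)$, the identity $t(I-P)\Psi=u-\Psi$ gives
$$
\mathcal E(\Psi)=\langle u-\Psi,u-\Psi\rangle+t\langle\Psi,(I-P)\Psi\rangle=\langle u,u-\Psi\rangle=\frac12\sum_{\ell=0}^\infty p_\ell\,\E|u(Z_\ell)-u(Z_0)|^2.
$$
Since $u$ is $\{0,1\}^m$-valued, $|u(x)-u(y)|^2\le\rho(x,y)+T$. Lemma~\ref{lem:markov} now yields $\mathcal E(\Psi)\lesssim\sum_\ell p_\ell(T+\ell T/t)=2T$. This proves~\eqref{eq:Psi}.

Let $\phi(a)=3a^2-2a^3$, and let $F$ be obtained by applying $\phi$ to each coordinate of a mapping $\Psi$ that satisfies~\eqref{eq:Psi}. The function $\phi$ fixes $0$ and $1$, and $0\le\phi'(a)=6a(1-a)\le6|a-z|$ for $a\in[0,1]$ and $z\in\{0,1\}$. Therefore
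$$
|\phi(a)-\phi(a')|\le6|a-a'|\big(|a-z|+|a-a'|\big)\qquad\forall\,a,a'\in[0,1],\ \forall\,z\in\{0,1\}.
$$
It follows that $\|F(x)-u(x)\|_1\le6|\Psi(x)-u(x)|^2\lesssim T$. If $\rho(x,y)\le T$ then $\omega(\rho(x,y))\le T$, so by Cauchy--Schwarz and~\eqref{eq:Psi},
$$
\|F(x)-F(y)\|_1\le6|\Psi(x)-\Psi(y)|\big(|\Psi(x)-u(x)|+|\Psi(x)-\Psi(y)|\big)\lesssim\sqrt{T\omega(\rho(x,y))}.
$$
By~\eqref{eq:omega}, this is the required bound.
\end{proof}

\section{The embedding}\label{sec:upper}

Let $X$ be a finite subset of $L_1$ with doubling constant $K$, and let $d$ be its metric. Fix $\e\in(0,1/3]$, $\delta\in(0,1/2]$ and $m\in\N$. Define
\begin{equation}\label{eq:parameters}
s\eqdef\frac{200\kappa}{\delta^3},\qquad T\eqdef\frac{C_1\kappa\log(sm)}{\delta},\qquad\tau\eqdef\frac Tm,\qquad\psi(a)\eqdef\frac{1-e^{-2a}}2,
\end{equation}
where $C_1$ is a large universal constant. The function $\psi$ is concave and $1$-Lipschitz, and $\psi(a)\asymp\min\{a,1\}$.

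\begin{lemma}\label{lem:cuts}
There is $u:X\to\{0,1\}^m$ such that for all $x,y\in X$ with $d(x,y)\le\delta^{-2}$,
\begin{equation}\label{eq:cuts}
\Big|\|u(x)-u(y)\|_1-m\psi(d(x,y))\Big|\lesssim\delta m\psi(d(x,y))+T.
\end{equation}
\end{lemma}

\begin{proof}
Since $X\subseteq L_1$, we can write $d(x,y)=\sum_{S\subseteq X}w_S|\1_S(x)-\1_S(y)|$ with $w_S\ge0$. Let $\{\nu_S\}_{S\subseteq X}$ be independent Poisson random variables with means $w_S$, let $\nu$ be an independent fair bit, and set
$$
v(x)=\nu+\sum_{S\subseteq X}\nu_S\1_S(x)\pmod2.
$$
Then $v(x)$ is a fair bit, and $\Pr[v(x)\ne v(y)]=\psi(d(x,y))$.

Let $x_j$, $R_j$ and $j(\cdot)$ be as in Lemma~\ref{lem:partition}, and let $v_1,\ldots,v_n$ be copies of $v$ that are independent of each other and of the radii. Put $\tilde v(x)=v_{j(x)}(x)$ and $p(x,y)=\Pr[\tilde v(x)\ne\tilde v(y)]$. If $d(x,y)\le2\delta^{-2}$ then $d(x,y)<s/40$, and hence
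\begin{equation}\label{eq:p}
|p(x,y)-\psi(d(x,y))|\le\Pr[j(x)\ne j(y)]\le\delta^3d(x,y)\lesssim\delta\psi(d(x,y)).
\end{equation}
Note that $\tilde v(x)$ depends only on those pairs $(R_j,v_j)$ for which $d(x,x_j)\le s/2$.

Let the coordinates of $\tilde u:X\to\{0,1\}^m$ be independent copies of $\tilde v$, and let $\mathcal N$ be a $1/m$-net of $X$. For $x,y\in\mathcal N$ with $d(x,y)\le2\delta^{-2}$, consider the event
$$
\mathcal A_{xy}\eqdef\Big\{\big|\|\tilde u(x)-\tilde u(y)\|_1-mp(x,y)\big|>\delta mp(x,y)+T\Big\}.
$$
By Bernstein's inequality, $\Pr[\mathcal A_{xy}]\le2e^{-\delta T/3}$. The events $\mathcal A_{xy}$ and $\mathcal A_{x'y'}$ depend on disjoint sets of independent variables unless $x',y'\in B(x,2s)$, and this ball contains $K^{O(\log(sm))}$ points of $\mathcal N$. The Lov\'asz Local Lemma~\cite{EL75} states that finitely many events of probability at most $p$, each independent of the family of all but $\Delta$ of the others, can all be avoided if $ep(\Delta+1)\le1$. By the choice of $T$ this condition holds when $C_1$ is large enough.

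Fix an outcome in which none of the events $\mathcal A_{xy}$ occurs, and let $u(x)$ be the value of $\tilde u$ at a point of $\mathcal N$ nearest to $x$. Passing to nearest net points changes $d(x,y)$ by at most $2/m$, so it changes $m\psi(d(x,y))$ by at most $2\le T$. Thus~\eqref{eq:cuts} follows from~\eqref{eq:p}.
\end{proof}

\begin{lemma}\label{lem:single}
Write $E(a)\eqdef\min\{\sqrt\kappa\,a,\sqrt{\tau a}\}$. There is $\Phi:X\to[0,1/m]^m$ such that for all $x,y\in X$, denoting $a=d(x,y)$, we have
\begin{equation}\label{eq:single}
\Big|\|\Phi(x)-\Phi(y)\|_1-\psi(a)\Big|\lesssim\delta\psi(a)+E(a)+\1_{\{a>\delta^{-2}\}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be as in Lemma~\ref{lem:cuts}. By~\eqref{eq:cuts} and the trivial bound $\|u(x)-u(y)\|_1\le m$, there is a universal constant $C$ such that $\|u(x)-u(y)\|_1\le Cmd(x,y)+CT$ for all $x,y\in X$. Apply Lemma~\ref{lem:smooth} with $\rho=Cmd$ and with $CT$ in place of $T$, and set $\Phi=F/m$.

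If $a>\delta^{-2}$ then~\eqref{eq:single} is trivial. If $a\le\tau$ then both $\|\Phi(x)-\Phi(y)\|_1$ and $\psi(a)\le a$ are $O(E(a))$. In the remaining case, \eqref{eq:cuts} and the bound $\|F-u\|_1\lesssim T$ show that the left hand side of~\eqref{eq:single} is $O(\delta\psi(a)+\tau)$, while $\tau\lesssim E(a)$.
\end{proof}

\subsection{Combining the scales}

As in Assouad's proof, we let widely separated scales share coordinates. For $j\in\Z$ set $r_j=e^{\delta j}$. Let $\Phi_j$ be the mapping that Lemma~\ref{lem:single} provides for $(X,d/r_j)$, translated so that it vanishes at a fixed point of $X$. Write
$$
\Lambda\eqdef\frac\kappa{\delta^2}\qquad\text{and}\qquad q\eqdef1+\left\lceil\frac1\delta\log\left(\delta^{-2}\Lambda^{\frac1{2\e}}\right)\right\rceil\lesssim\frac{\log\Lambda}{\e\delta}.
$$
Define $f=(f_1,\ldots,f_q):X\to\ell_1^{qm}$ by
$$
f_i\eqdef\delta\sum_{j\equiv i\ (\mathrm{mod}\ q)}r_j^\alpha\Phi_j.
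$$
These series converge, because by Lemma~\ref{lem:single},
\begin{equation}\label{eq:crude}
\|\Phi_j(x)-\Phi_j(y)\|_1\lesssim\min\left\{1,\frac{\sqrt\kappa\,d(x,y)}{r_j}\right\}.
\end{equation}

\begin{lemma}\label{lem:glue}
Denote $\Theta\eqdef\sqrt\kappa\,(\tau/\kappa)^\e$ and $I\eqdef\int_0^\infty a^{-\alpha-1}\psi(a)\,da\asymp1/\e$. For all distinct $x,y\in X$ we have
\begin{equation}\label{eq:glue}
\left|\frac{\|f(x)-f(y)\|_1}{d(x,y)^\alpha}-I\right|\lesssim\frac{\delta+\Theta}\e.
\end{equation}
Moreover, there is a universal constant $c_1>0$ such that if $\delta\le c_1\e$ and $\tau\le c_1$, then $\|f(x)-f(y)\|_1\gtrsim d(x,y)^\alpha$.
\end{lemma}

\begin{proof}
Write $a_j=d(x,y)/r_j$ and $b_j=a_j^{-\alpha}\|\Phi_j(x)-\Phi_j(y)\|_1$. The set
$$
W=\left\{j\in\Z:\ \Lambda^{-\frac1{2\e}}\le a_j\le\delta^{-2}\right\}
$$
meets each residue class modulo $q$ at most once. By~\eqref{eq:crude}, summing two geometric series,
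$$
\delta\sum_{j\notin W}b_j\lesssim\frac{\sqrt\kappa\,\Lambda^{-1/2}}\e+\delta^{2\alpha}\lesssim\frac\delta\e.
$$
The triangle inequality in each of the $q$ blocks therefore gives
\begin{equation}\label{eq:sum b}
\frac{\|f(x)-f(y)\|_1}{d(x,y)^\alpha}=\delta\sum_{j\in\Z}b_j+O\left(\frac\delta\e\right).
\end{equation}

The logarithms of $a^{-\alpha}\psi(a)$ and $a^{-\alpha}E(a)$ are $1$-Lipschitz functions of $\log a$, so the corresponding Riemann sums equal the integrals up to a factor of $1+O(\delta)$. Thus $\delta\sum_ja_j^{-\alpha}\psi(a_j)=(1+O(\delta))I$, and since $\alpha\ge2/3$,
$$
\delta\sum_{j\in\Z}a_j^{-\alpha}E(a_j)\lesssim\sqrt\kappa\int_0^{\tau/\kappa}a^{\e-1}da+\sqrt\tau\int_{\tau/\kappa}^\infty a^{-\alpha-\frac12}da=\frac\Theta\e+\frac\Theta{\alpha-\frac12}\lesssim\frac\Theta\e.
$$
The last term of~\eqref{eq:single} contributes $O(\delta^{2\alpha})$ to $\delta\sum_jb_j$. Substituting~\eqref{eq:single} into~\eqref{eq:sum b} now gives~\eqref{eq:glue}.

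If $\delta$ and $\tau$ are small enough, then~\eqref{eq:single} shows that $b_j\gtrsim1$ whenever $a_j\in[1/2,1]$. Hence $\delta\sum_jb_j\gtrsim1$, and the last assertion follows from~\eqref{eq:sum b}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main} and Theorem~\ref{thm:tradeoff}]
Take
$$
m=\left\lceil\frac{C_2\log\Lambda}{\e\delta}\Lambda^{\frac1{2\e}}\right\rceil.
$$
Then $\log(sm)\lesssim\log C_2+\e^{-1}\log\Lambda$. If $C_2$ is a large enough universal constant, it follows from~\eqref{eq:parameters} that $\tau/\kappa\le\Lambda^{-1/(2\e)}$, i.e., $\Theta\le\delta$. By~\eqref{eq:glue}, for $\delta$ below a universal constant $f$ embeds $(X,d^\alpha)$ with distortion $1+O(\delta)$ in dimension
$$
qm\lesssim\left(\frac{\log\Lambda}{\e\delta}\right)^2\Lambda^{\frac1{2\e}}.
$$
Dividing $\delta$ by a universal constant and absorbing $\e^{-2}$ into $C^{1/(2\e)}$, we obtain~\eqref{eq:explicit}, and hence the upper bound in~\eqref{eq:main}.

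For Theorem~\ref{thm:tradeoff} take $\delta=c_1\e$ and $m=\lceil\kappa^b(\log\kappa)^2\rceil$, where $b=\max\{1,(1-2\gamma)/(2\e)\}$. As $K\to\infty$ we have $\tau=o(\kappa^{1-b})=o(1)$ and $\Theta=o(\kappa^{1/2-b\e})=o(\kappa^\gamma)$. By Lemma~\ref{lem:glue} the distortion of $f$ is $O((1+\Theta)/\e)=o(\kappa^\gamma)$, and its dimension is $qm=\kappa^{b+o(1)}$.
\end{proof}

\section{Snowflakes of hyperplane arrangements}\label{sec:lower}

Fix integers $M,r\ge2$. By the restricted isometry property of random sign matrices (see~\cite{BDDW08}), there are $k\lesssim r\log M$ and unit vectors $u_1,\ldots,u_M\in\R^k$ such that $Ua\eqdef\sum_{i=1}^Ma_iu_i$ satisfies
\begin{equation}\label{eq:RIP}
\tfrac12|a|\le|Ua|\le2|a|\qquad\text{whenever $a\in\R^M$ has at most $r$ nonzero coordinates.}
\end{equation}
(If $r\ge M$, take orthonormal vectors.) We will use the following standard consequence.
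\begin{equation}\label{eq:shelling}
|Ua|\le2|a|+\frac{2\|a\|_1}{\sqrt r}\qquad\text{and}\qquad|a|\le2|Ua|+\frac{5\|a\|_1}{\sqrt r}\qquad\forall\,a\in\R^M.
\end{equation}
To verify it, split $a=a^0+a^1+\cdots$ into blocks of $r$ coordinates, in decreasing order of magnitude. Then $\sum_{j\ge1}|a^j|\le\|a\|_1/\sqrt r$, and~\eqref{eq:RIP} applies to each block.

By~\eqref{eq:RIP} the hyperplanes $H_i=u_i^\perp$ are distinct. For $z\in\R^k$ outside their union write $x(z)=(\sign\langle z,u_i\rangle)_{i=1}^M$. Let $X\subseteq\{-1,1\}^M$ be the set of all such sign vectors, and let $d(x,y)$ be the fraction of the coordinates in which $x$ and $y$ differ. Then $X$ is isometric to a subset of $L_1$. Since $M$ hyperplanes cut $\R^k$ into at most $(M+1)^k$ cells,
\begin{equation}\label{eq:size}
\log|X|\lesssim r(\log M)^2.
\end{equation}

Below, $G,G',G''$ are independent standard Gaussian vectors in $\R^k$. We have $\E d(x(G),x(G'))=1/2$, and for $\lambda\ge1$ and $\sigma>0$,
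\begin{equation}\label{eq:noise}
\E d\big(x(\lambda G),x(\lambda G+\sigma G')\big)=\frac1\pi\arctan\left(\frac\sigma\lambda\right)\le\sigma.
\end{equation}
We identify a function on $X$ with the corresponding piecewise constant function on $\R^k$.

In this section we allow $\e\in[0,1/3]$. Fix $D\ge1$, and suppose that $F=(f_1,\ldots,f_N):X\to\ell_1^N$ satisfies
\begin{equation}\label{eq:F}
\|F(x)-F(y)\|_1\le d(x,y)^\alpha\quad\forall\,x,y\in X,\qquad\text{and}\qquad\E\|F(G)-F(G')\|_1\ge\frac1D.
\end{equation}
Suppose also that, for a large universal constant $C_3$,
\begin{equation}\label{eq:r}
r\ge C_3D^2M^{2\e}.
\end{equation}

For $\sigma>0$ write $F^\sigma(z)=(f_l^\sigma(z))_{l=1}^N\eqdef\E F(z+\sigma G)$, and let $\varphi_\sigma$ be the density of $\sigma G$. Let $[f_l]_i(w)$ be the jump of $f_l$ at $w\in H_i$ in the direction $u_i$. The divergence theorem, applied in each cell, gives
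\begin{equation}\label{eq:gradient}
\nabla f_l^\sigma(z)=Ua_l^\sigma(z),\qquad\text{where}\quad a_{l,i}^\sigma(z)\eqdef\int_{H_i}[f_l]_i(w)\varphi_\sigma(z-w)\,dw.
\end{equation}
For almost every $w\in H_i$ the two cells adjacent to $w$ are at distance $1/M$, so $\sum_l|[f_l]_i(w)|\le M^{-\alpha}$. Consequently,
\begin{equation}\label{eq:column}
\sum_{l=1}^N|a_{l,i}^\sigma(z)|\le\frac{M^{-\alpha}}{\sqrt{2\pi}\,\sigma}\exp\left(-\frac{\langle z,u_i\rangle^2}{2\sigma^2}\right).
\end{equation}
Integrating~\eqref{eq:column} and summing over $i$, we see that
\begin{equation}\label{eq:l1}
\sum_{l=1}^N\E\|a_l^\sigma(\lambda G)\|_1\le M^\e\qquad\forall\,\lambda\ge1.
\end{equation}

\begin{lemma}\label{lem:coarse}
For every $0<\sigma\le(4D)^{-3/2}$ we have
\begin{equation}\label{eq:coarse}
\sum_{l=1}^N\E|a_l^\sigma(G)|\gtrsim\frac1D.
\end{equation}
Consequently, $N\gtrsim D^{-7/2}M^{1-2\e}$.
\end{lemma}

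\begin{proof}
By~\eqref{eq:noise}, \eqref{eq:F} and Jensen's inequality, $\E\|F(G)-F^\sigma(G)\|_1\le\sigma^\alpha\le1/(4D)$. Hence $\E\|F^\sigma(G)-F^\sigma(G')\|_1\ge1/(2D)$. Every smooth $h:\R^k\to\R$ satisfies $\E|h(G)-h(G')|\le\sqrt{\pi/2}\,\E|\nabla h(G)|$ (see~\cite{Pis86}). Applying this to each coordinate, and then using~\eqref{eq:gradient}, \eqref{eq:shelling} and~\eqref{eq:l1}, we get
$$
\frac1D\lesssim\sum_{l=1}^N\E|Ua_l^\sigma(G)|\le2\sum_{l=1}^N\E|a_l^\sigma(G)|+\frac{2M^\e}{\sqrt r}.
$$
In view of~\eqref{eq:r}, this proves~\eqref{eq:coarse}.

By~\eqref{eq:column} we have $|a_l^\sigma|^2\le\sigma^{-1}M^{-\alpha}\|a_l^\sigma\|_1$. So, by Cauchy--Schwarz and~\eqref{eq:l1}, the left hand side of~\eqref{eq:coarse} is at most $\sqrt{NM^{\e-\alpha}/\sigma}$. The choice $\sigma=(4D)^{-3/2}$ gives the bound on $N$.
\end{proof}

Lemma~\ref{lem:coarse} does not exclude coordinates that are sums of many small jumps with random signs. Such coordinates are too rough at intermediate scales, and the next lemma exploits this.

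\begin{lemma}\label{lem:fine}
Let $B=C_4D\log M$, where $C_4$ is a large universal constant. If $r\ge B^{33}$ then $N\gtrsim B^{-19}M^{1-\e}$.
\end{lemma}

\begin{proof}
Define
$$
L=\sqrt{2\log M},\qquad\eta=\frac{1}{16D^{3/2}},\qquad\sigma=B^{-11},\qquad\sigma_0=\sqrt{\sigma^2+\eta^2},\qquad\beta=\sigma^{3/2}.
$$
Then $\eta\le\sigma_0\le(4D)^{-3/2}$ and $\beta^2\ge1/r$. By the definition of $a_l^\sigma$ in~\eqref{eq:gradient},
\begin{equation}\label{eq:semigroup}
a_l^{\sigma_0}(z)=\E a_l^\sigma(z+\eta G').
\end{equation}

We claim that there is cancellation in the average~\eqref{eq:semigroup}: for all $l$ and $z$,
\begin{equation}\label{eq:cancel}
|a_l^{\sigma_0}(z)|\lesssim\frac{M^{-\alpha}}{\beta\eta}+\sqrt{\frac{L\sigma}\eta}\,\E|a_l^\sigma(z+\eta G')|.
\end{equation}
To prove this, take a unit vector whose scalar product with $a_l^{\sigma_0}(z)$ is $|a_l^{\sigma_0}(z)|$. Write it as $b'+b$, where $b'$ consists of the coordinates of magnitude larger than $\beta$. Then $\|b'\|_1\le1/\beta$, so~\eqref{eq:column} gives $\langle b',a_l^{\sigma_0}(z)\rangle\le M^{-\alpha}/(\beta\eta)$. It remains to treat $b$, which satisfies $|b|\le1$ and $\|b\|_\infty\le\beta$.

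Let $\chi:\R\to[0,1]$ be a $1/(L\sigma)$-Lipschitz function that equals $1$ on $[-L\sigma,L\sigma]$ and vanishes outside $[-2L\sigma,2L\sigma]$. Set
$$
h(w)\eqdef\left(\sum_{i=1}^Mb_i^2\chi(\langle w,u_i\rangle)^2\right)^{1/2}\le1.
$$
If $|\langle w,u_i\rangle|>L\sigma$ then $|a_{l,i}^\sigma(w)|\le M^{-\alpha-1}/\sigma$, by~\eqref{eq:column}. Therefore
\begin{equation}\label{eq:near far}
\langle b,a_l^\sigma(w)\rangle\le h(w)|a_l^\sigma(w)|+\frac{M^{-\alpha}}\sigma.
\end{equation}
The density of $\langle z+\eta G',u_i\rangle$ is at most $1/(2\eta)$, so $\E h(z+\eta G')^2\le2L\sigma/\eta$.

Next, let $v\in\R^k$ be a unit vector. By~\eqref{eq:RIP} and duality, the $r$ largest of the numbers $\langle v,u_i\rangle^2$ sum to at most $4$, and so each of the others is at most $4/r$. Hence $\sum_ib_i^2\langle v,u_i\rangle^2\le4\beta^2+4/r\le9\beta^2$. This shows that $h$ is $3\beta/(L\sigma)$-Lipschitz. By Gaussian concentration, outside an event of probability at most $e^{-L^2/2}=1/M$ we have
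$$
h(z+\eta G')\le\sqrt{\frac{2L\sigma}\eta}+\frac{3\beta}\sigma\lesssim\sqrt{\frac{L\sigma}\eta}.
$$
By~\eqref{eq:column} we always have $|a_l^\sigma(w)|\le\sqrt M\,M^{-\alpha}/\sigma$, so the exceptional event contributes at most $M^{-\alpha}/\sigma$ to the expectation of $h|a_l^\sigma|$ at $z+\eta G'$. Since $\sigma\ge\beta\eta$, the claim~\eqref{eq:cancel} now follows from~\eqref{eq:semigroup} and~\eqref{eq:near far}.

We next use the H\"older condition at the scale $\sigma$. Any two values of $f_l$ differ by at most $1$. So, for every unit vector $v$ and almost every $w$, distinguishing whether or not $|\langle G'',v\rangle|\le L$,
$$
\langle\nabla f_l^\sigma(w),v\rangle=\frac1\sigma\E\big[(f_l(w+\sigma G'')-f_l(w))\langle G'',v\rangle\big]\le\frac L\sigma\E|f_l(w+\sigma G'')-f_l(w)|+\frac1{\sigma M}.
$$
Take the supremum over $v$, sum over $l$, and average over $w=G+\eta G'$. By~\eqref{eq:noise} and~\eqref{eq:F} we obtain $\sum_l\E|\nabla f_l^\sigma(G+\eta G')|\le L\sigma^{\alpha-1}+N/(\sigma M)$. Together with the second inequality of~\eqref{eq:shelling}, and with~\eqref{eq:l1} and~\eqref{eq:r}, this gives
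\begin{equation}\label{eq:fine}
\sum_{l=1}^N\E|a_l^\sigma(G+\eta G')|\lesssim L\sigma^{-1/3}+\frac{N}{\sigma M}.
\end{equation}

Combining~\eqref{eq:coarse} at the scale $\sigma_0$ with~\eqref{eq:cancel} and~\eqref{eq:fine}, and using $\sigma\sqrt L\le1$, we get
$$
\frac1D\lesssim\frac{NM^{-\alpha}}{\beta\eta}+\frac{L^{3/2}\sigma^{1/6}}{\sqrt\eta}.
$$
The last term is $O(B^{3/4-11/6})=O(1/B)$, so it can be absorbed into the left hand side if $C_4$ is large enough. Thus $N\gtrsim M^\alpha\beta\eta/D\gtrsim B^{-19}M^\alpha$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main} and Theorem~\ref{thm:tradeoff}]
Suppose that $(X,d^\alpha)$ embeds into $\ell_1^N$ with distortion at most $D_0$. Since $d^\alpha\ge d$, a rescaling of the embedding satisfies~\eqref{eq:F} with $D=2D_0$. Take $r=\lceil C_3D^2M^{2\e}\rceil$, and let $M$ be the largest integer for which~\eqref{eq:size} guarantees that $|X|\le K$.

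If $D_0$ is fixed then $M=(\log K)^{\frac1{2\e}-o(1)}$, and $r\ge B^{33}$ once $K$ is large. Lemma~\ref{lem:fine} gives $N\ge(\log K)^{\frac{1-\e}{2\e}-o(1)}$, which is the lower bound in~\eqref{eq:main}.

If $D_0=(\log K)^\gamma$ then $M=(\log K)^{\frac{1-2\gamma}{2\e}-o(1)}$, and Lemma~\ref{lem:coarse} gives
$$
N\ge(\log K)^{\frac{1-2\gamma}{2\e}-1-\frac{3\gamma}2-o(1)}.
$$
Since $\gamma<1/2$, this implies the lower bound in Theorem~\ref{thm:tradeoff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
Take $\e=0$, $r=\lceil C_3D^2\rceil$ and $M=\lfloor\exp(c\sqrt{\log n}/D)\rfloor$. If $M<2$ then the conclusion only asks that $N\gtrsim 1$, and a two-point space will do. Otherwise, \eqref{eq:size} shows that $|X|\le n$ when $c$ is small enough. Let $\mu$ be the law of $x(G)$, and apply Lemma~\ref{lem:coarse}.
\end{proof}

\end{document}
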